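# Tensor tomography of every rank and scattering rigidity for magnetic systems near a convex boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension at least three, we invert the local magnetic ray transform near a strictly convex boundary point, for tensors of every rank and with an arbitrary connection and Higgs field. The stability estimate loses half a derivative, which is optimal. We also solve the corresponding nonlinear problem: the local scattering relation, without travel times, determines both the metric and the magnetic field up to a diffeomorphism. Both results become global under a convex foliation condition.

## 1. Results

Let $(M,g)$ be a smooth Riemannian manifold with boundary, of dimension $n\ge3$. A *force* is a smooth field $E(z,v)\in T_zM$, polynomial of degree at most two in $v$ and orthogonal to $v$ when $|v|=1$. The equation $\nabla_{\dot\gamma}\dot\gamma=E(\gamma,\dot\gamma)$ defines a flow $\varphi_t$ on $SM$, with generator $X$.

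The system is *magnetic* if $\langle E(z,v),\cdot\rangle=\Omega(v,\cdot)$ for a closed 2-form $\Omega$. Other examples come from non-closed 2-forms, Gaussian thermostats, and metric connections with torsion. We extend $M,g,E$ smoothly across the boundary.

A function on $SM$ has *degree $\le m$* if it is a polynomial of degree $\le m$ on each fibre. Equivalently, it is a sum of symmetric tensors of ranks $m$ and $m-1$. Negative degree means zero. In coordinates, $X=v^i\partial_{z^i}+G^i(z,v)\partial_{v^i}$ with $G$ of degree $\le2$, so $X$ raises degrees by at most one.

Let $A$ be a smooth complex $d\times d$ matrix function of degree $\le1$, that is, a connection plus a Higgs field. The ray transform of a $\mathbb C^d$-valued function $f$ is
$$If(\gamma)=\int W(t)f(\gamma(t),\dot\gamma(t))\,dt,\qquad \dot W=WA,\quad W(0)=\mathrm{Id}.$$
It annihilates $(X+A)q$ whenever $q$ vanishes over $\partial M$.

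Write $M=\{\rho\ge0\}$. The boundary is *strictly convex* at $p$ if $X^2\rho<0$ on $S_p\partial M$. In that case choose coordinates $(\rho,y)$ centred and orthonormal at $p$, and put
$$x=c-\rho-\kappa|y|^2,\qquad O=M\cap\{x>0\},\qquad Q_j=\{0<x\le jc,\ \kappa|y|^2\le jc\}.$$
Here $c>0$ is small, and $\kappa>0$ is fixed so that $X^2x>0$ on $S_p\partial M$.

Let $\mathcal M$ be the manifold of unit vectors tangent to level sets of $x$ at interior points of $Q_5$. The short trajectory through such a vector either misses $M$ or meets it in one segment, contained in $O$, with ends on $\partial M$. As in [Z1], we extend $f$ by zero. Then $If$ is a function on $\mathcal M$ that involves only $O$-local trajectories.

**Theorem 1.** Let $\partial M$ be strictly convex at $p$, let $m\ge0$, and let $c$ be small enough. To each $f$ of degree $\le m$ with coefficients in $L^2(O)$ one can assign, linearly, a function $q$ of degree $\le m-1$ with coefficients in $H^1_{\rm loc}(O)$ and $q|_{\partial M}=0$, such that
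$$\|f-(X+A)q\|_{H^{s-1/2}(K)}\le C_{K,s}\|If\|_{H^s(\mathcal M)}$$
for all $s\ge0$ and all compact $K\subset O$. The set $K$ may meet $\partial M$. In particular, $If$ determines $f-(X+A)q$. If $f$ is smooth and $If=0$, then $q$ is smooth.

Since $I$ maps $H^{s-1/2}_{\rm comp}$ to $H^s$, the exponent cannot be improved, already for $m=0$.

Now consider a second system $(\tilde M,\tilde g,\tilde E)$ whose boundary is identified isometrically with $\partial M$. Unit vectors over the two boundaries are identified through their tangential and inward normal components. The *scattering relation* sends the entry vector of a trajectory to its exit vector. We consider two hypotheses:

- **(a)** Both systems are magnetic, and their scattering relations agree.
- **(b)** The forces are arbitrary, and both the scattering relations and the travel times agree.

**Theorem 2.** Suppose both boundaries are strictly convex at $p$, and (a) or (b) holds near $S_p\partial M$. Then there is a diffeomorphism $\psi$ between neighbourhoods of $p$, fixing the boundary pointwise, with $\psi^*\tilde g=g$ and $\psi^*\tilde E=E$ on unit vectors. In case (a), $\psi^*\tilde\Omega=\Omega$.

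**Theorem 3.** Let $M$ be compact, connected and non-trapping, with strictly convex boundary. Suppose there are $h\in C^\infty(M)$ and $h_0\in\mathbb R$ such that $\{h>h_0\}$ is dense and, over this set, $dh\ne0$ and $X^2h>0$ wherever $Xh=0$.

1. If $f$ is smooth of degree $\le m$ and $If=0$, then $f=(X+A)q$ with $q$ smooth, of degree $\le m-1$, and zero over $\partial M$.
2. If $\tilde M$ is compact and connected with strictly convex boundary, and (a) or (b) holds for all entering vectors, then the conclusion of Theorem 2 holds with a diffeomorphism $\psi:M\to\tilde M$.

The hypotheses on $M$ are those of the global theorem of [Z1].

### Previous results and what is new

Uhlmann and Vasy [UV] inverted the local geodesic transform of functions. For geodesics without attenuation, ranks one and two were treated in [SUV1]. Rank four was treated in [dHUZ], whose authors note that the proof adapts to every rank. Connections and Higgs fields were treated in [PSUZ], for geodesics and degree $\le1$.

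For magnetic flows, Zhou [Z1] treated $m\le2$ and $A=0$, with $H^{s-1}$ in place of $H^{s-1/2}$. Magnetic results of higher rank are known on simple surfaces [A], and on closed manifolds under a negative curvature condition [B]. Magnetic injectivity in every rank is the hypothesis of the light ray theorem of [OPS]. The exponent $1/2$ was obtained for simple metrics and ranks $\le2$ in [AS].

Theorems 1 and 3(1) remove the restriction on the rank in [Z1], allow attenuation, and allow non-magnetic forces. Theorem 1 also improves the estimate by half a derivative. To my knowledge, the attenuated statements for $m\ge2$ are new even for geodesics.

For $E=\tilde E=0$, local rigidity and lens rigidity under a convex foliation are due to Stefanov, Uhlmann and Vasy [SUV2]. For magnetic systems, Zhou [Z2] proved such results in a *fixed conformal class*, given the travel times and the tangential boundary values of $\Omega$. Other magnetic rigidity results assume analyticity [HV], or simplicity together with further hypotheses [DPSU]. Theorems 2 and 3(2) in case (a) need none of these assumptions.

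### Method

The new idea is to impose the gauge condition on the *solution* of the transport equation: certain fibre averages of it must vanish. This gauge is elliptic, and in the nonlinear problem it is achieved by averaging a conjugacy of the flows. All three theorems then follow from one estimate, Proposition 5.

The artificial boundary and layer stripping come from [UV, SUV2]. The parabolic scaling with a small parameter is as in [V]. Subtracting two equations of motion is a variant of the pseudo-linearization of [SU].

## 2. The model problem

Let $\mathcal C=\mathbb R\times S^{n-2}\subset\mathbb R^n$, with points $w=(\Lambda,\omega)$, and let $\mathcal C_1=\{|\Lambda|<1\}$. Normalize $d\omega$ to have mass one. Fix an even $\chi\ge0$ in $C_c^\infty(-1,1)$ with integral one, and write
$$\langle U\rangle=\int\chi(\Lambda)U(w)\,dw .$$
Vectors in $\mathbb C^n$ are split as $U=(U_0,U')\in\mathbb C\times\mathbb C^{n-1}$.

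Let $\mathcal P_m$ be the span of the monomials in $(\Lambda,\omega)$ of degree $\le m$ in which $\omega_{n-1}$ has exponent at most one. On each quadric $\varepsilon^2\Lambda^2+|\omega|^2=1$, including $\mathcal C$, a polynomial of degree $\le m$ agrees with a unique element of $\mathcal P_m$.

We treat two cases together. Each specifies an order $k$, a space $\mathcal E$ of $\mathbb C^d$-valued polynomials, and matrices $J_\varepsilon$, $N(\omega)$ and $\Gamma_0(w)$.

**Case A.** Here $k\in\{1,2\}$, $\mathcal E=\mathcal P_m^d$, $J_\varepsilon=\mathrm{Id}$ and $N=0$. The vector $\Gamma_0(w)U$ lists the products of the components of $U$ with the monomials in $\mathcal P_{m-k}$.

**Case B** (used only for hypothesis (a)). Here $k=2$, $d=n$, and
$$\mathcal E=\{b+wh:\ b\in\mathcal P_2^n,\ h\in\mathcal P_2\text{ homogeneous quadratic}\},$$
$$J_\varepsilon U=(U_0/\varepsilon,U'),\qquad N(\omega)U=(\nu(\omega)\cdot U',0),\qquad \Gamma_0(w)U=(U,\omega\cdot U'),$$
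where $\nu$ is any smooth function.

In both cases $\mathcal E$ restricts injectively to $\mathcal C$. The map $q\mapsto\langle\Gamma_0q\rangle$ is injective on $\mathcal P_{m-k}^d$ in Case A, and on $\mathbb C^n+\mathbb Cw$ in Case B.

Let $a(\omega)$ be a polynomial of degree $\le2$, positive on $S^{n-2}$. For $V:\mathbb R^n\to\mathcal E$ define
$$\mathcal R_\pm V(Z,w)=-\int_0^{\pm\infty}(-T)^{k-1}(\mathrm{Id}+TN)\,V\big(Z+(\Lambda T+\tfrac12aT^2,\omega T)\big)(\Lambda+aT,\omega)\,dT. \tag{1}$$
For $\zeta=(\xi,\eta)\in\mathbb R^n$ put $\varkappa=i\xi-1$ and
$$H(T)=\exp\big(\varkappa(\Lambda T+\tfrac12aT^2)+i\eta\cdot\omega T\big).$$
The Fourier multiplier of $e^{Z_0}\mathcal R_\pm e^{-Z_0}$, acting on $e\in\mathcal E$, is
$$s_\pm(\zeta)e=-\int_0^{\pm\infty}(-T)^{k-1}(\mathrm{Id}+TN)H(T)\,e(\Lambda+aT,\omega)\,dT.$$
Setting $a=0$ and $N=0$ in (1) gives the leading singularity of the kernel. Its Fourier transform is the following distribution in $w$:
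$$s^\infty_\pm(\zeta)e=\big(i(\zeta\cdot w\pm i0)\big)^{-k}e(w),\qquad\zeta\neq0.$$

**Lemma 4.** Let $\sigma_\pm$ denote either $s_\pm(\zeta)$ or $s_\pm^\infty(\zeta)$. If $e\in\mathcal E$ satisfies $\sigma_+e=\sigma_-e$ on $\mathcal C_1$ and $\langle\Gamma_0\sigma_+e\rangle=0$, then $e=0$.

*Proof for $s^\infty_\pm$.* The function $\zeta\cdot w$ on $\mathcal C$ has nonzero differential at its zeros, because $w$ and $T_w\mathcal C$ span $\mathbb R^n$. The first hypothesis says that $\delta^{(k-1)}(\zeta\cdot w)e=0$. So $e$ vanishes to order $k$ on $\mathcal C_1\cap\zeta^\perp$. We claim:

$(*)$ A polynomial of degree $\le l$ vanishing on $\mathcal C_1\cap\zeta^\perp$ equals, on $\mathcal C$, the product of $\zeta\cdot w$ and a polynomial of degree $\le l-1$.

If $\xi\ne0$, divide by $\xi\Lambda+\eta\cdot\omega$. The remainder depends only on $\omega$ and vanishes on the nonempty open set $|\eta\cdot\omega|<|\xi|$. It therefore vanishes on the connected sphere $S^{n-2}$.

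If $\xi=0$, rotate and rescale so that $\zeta\cdot w=\omega_1$, and write $\omega=(\omega_1,\omega'')$. The coefficient of each power of $\Lambda$, restricted to $\omega_1=0$, vanishes when $|\omega''|=1$. It is thus divisible by $|\omega''|^2-1$, which equals $-\omega_1^2$ on $\mathcal C$. This proves $(*)$.

It follows that $e=(i\zeta\cdot w)^kq$ and $\sigma_+e=q$. In Case A we have $q\in\mathcal P^d_{m-k}$, so $q=0$.

In Case B, $q$ has degree $\le1$. Since $w\wedge e$ has degree $\le3$, $(*)$ shows that $w\wedge q$ has degree $\le1$ on $\mathcal C$. Write the linear part of $q$ as $(b_0\Lambda+l_0(\omega),\,b_1\Lambda+l_1(\omega))$. The coefficients of $\Lambda^2$ and $\Lambda$ in $\Lambda q'-\omega q_0$ give $b_1=0$ and $l_1(\omega)=b_0\omega$. The remaining term $\omega\,l_0(\omega)$ is even and of degree $\le1$ on the sphere, hence constant. This forces $l_0=0$. Thus $q\in\mathbb C^n+\mathbb Cw$, so $q=0$.

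*Proof for $s_\pm$.* The operator $L=a\partial_\Lambda+\varkappa\Lambda+i\eta\cdot\omega$ raises degrees by at most one, and
$$\partial_T\big[H(T)q(\Lambda+aT,\omega)\big]=H(T)(Lq)(\Lambda+aT,\omega).$$
Consider Case A. Since $\varkappa\ne0$, we can repeatedly cancel the highest power of $\Lambda$ and write
$$e=Lq+r_0(\omega)\quad(k=1),\qquad e=L^2q+Lr_1(\omega)+r_0(\omega)\quad(k=2),$$
with $q$ of degree $\le m-k$. Integration by parts gives $\sigma_\pm L^kq=q$. It also shows that $(\sigma_+-\sigma_-)e$ equals
$$-r_0\int_{\mathbb R}H\,dT\quad(k=1),\qquad -\Big(r_1+r_0\,\frac{\Lambda+i\eta\cdot\omega/\varkappa}{a}\Big)\int_{\mathbb R}H\,dT\quad(k=2).$$
The Gaussian integral is nonzero, so the remainders vanish. Hence $e=L^kq$ and $\sigma_+e=q$. The second hypothesis now gives $q=0$.

In Case B, the last $n-1$ components do not involve $N$. The same computation gives $e'=L^2q'$ and $(\sigma_+e)'=q'$, with $q'$ of degree $\le1$. As $e'$ has no $\Lambda^3$ term, $q'$ is independent of $\Lambda$. So $\varkappa^2q'$ is the coefficient of $\Lambda^2$ in $e'$, which lies in $\mathbb C^{n-1}+\mathbb C\omega$. The conditions $\langle q'\rangle=0$ and $\langle\omega\cdot q'\rangle=0$ give $q'=0$, and thus $e'=0$.

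Writing $e=b+wh$, we see that $\omega_1h\in\mathcal P_2$, so $h=0$. Now $Ne=0$, and Case A with $m=k=2$ applies to the first component. ∎

## 3. The main estimate

Use coordinates $z=(x,y)$ near $p$. Choose an orthonormal frame whose first vector is $\nabla x/|\nabla x|$ and which equals the coordinate frame at $p$. Write $v=(\lambda,v')$ in this frame. The function
$$a(\omega)=X^2x\,(p,(0,\omega))$$
is positive and has degree $\le2$.

Fix a small neighbourhood $\mathcal U$ of $S_p\partial M$ on which $X^2x\ge a_0$ and $X^2\rho\le-a_0$, where $a_0>0$. Fix a small $\delta>0$ such that trajectories starting close to $S_p\partial M$ remain in $\mathcal U$ for $|t|\le2\delta$.

For a large parameter $\tau$, set
$$\varepsilon=\varepsilon(z)=\sqrt{x/\tau},\qquad v_z(w)=\big(\varepsilon\Lambda,\sqrt{1-\varepsilon^2\Lambda^2}\,\omega\big),\qquad \iota_z(Z)=z+(\varepsilon^2Z_0,\varepsilon Z').$$
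The *band* is the set of vectors $(z,v_z(w))$ with $z\in Q_4$ and $w\in\mathcal C_1$. Hats will denote values at time $t$ along a trajectory. For a trajectory starting in the band,
$$\hat x\ge x-C\varepsilon^2+a_0t^2/4\ge x/2,\qquad |t|\le\delta. \tag{2}$$
In particular, for small $c$ it lies outside $Q_2$ when $\delta/2\le|t|\le\delta$.

Consider an operator $P=X^k+\sum_{i<k}A_iX^i$ on $\mathcal U$ with matrix coefficients, and a matrix function $\Gamma(z,\varepsilon,w)$ with $\Gamma(p,0,w)=\Gamma_0(w)$. We allow $A_i$ and $\Gamma$ to depend on $(c,\tau)$, provided they remain bounded in $C^\infty$. The $A_i$ need not be polynomial in $v$. We always evaluate $\Gamma$ at $\varepsilon=\varepsilon(z)$.

Given $F\in L^2_{\rm loc}(\{x>0\};\mathcal E)$ supported in $Q_2$, define $f$ by
$$J_\varepsilon f(z,v)=F(z)(\lambda/\varepsilon,v'). \tag{3}$$
On the band, let $u_+$ and $u_-$ solve $Pu=f$ along trajectories, with zero Cauchy data at times $\delta$ and $-\delta$ respectively. Variation of constants gives
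$$u_\pm(z,v)=-\int_0^{\pm\delta}(-t)^{k-1}\big(\mathrm{Id}+tW_1(z,v,t)\big)f(\varphi_t(z,v))\,dt, \tag{4}$$
with $W_1$ bounded in $C^\infty$. Put
$$U_\pm(z,w)=\varepsilon^{-k}J_\varepsilon u_\pm(z,v_z(w)),\qquad \|F\|_\tau=\sup_{z:\,x>0}x^\tau\|F\circ\iota_z\|_{H^{-k}(B)},$$
where $B$ is the unit ball in $\mathbb R^n$.

By Lemma 4 and compactness of the unit sphere, there are finitely many $\phi_l\in C_c^\infty(\mathcal C_1)$ for which
$$e\longmapsto\Big(\Big(\int\phi_l\,(s_+^\infty-s_-^\infty)e\,dw\Big)_l,\ \langle\Gamma_0s_+^\infty e\rangle\Big) \tag{5}$$
is injective for every $\zeta\ne0$. Define
$$\mathcal TF=\Big(\Big(\int\phi_l\,(U_+-U_-)\,dw\Big)_l,\ \langle\Gamma U_+\rangle\Big).$$

**Proposition 5.** For all sufficiently small $c$ and large $\tau$, the operator $\mathcal T$ is pseudodifferential of order $-k$ in the interior of $Q_3$, with injective principal symbol. Moreover, if $\|F\|_\tau<\infty$, then
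$$\|F\|_\tau\le C\sup_{z\in Q_3}x^\tau\Big(\|(U_+-U_-)\circ\iota_z\|_{L^2(B\times\mathcal C_1)}+\|\langle\Gamma U_+\rangle\circ\iota_z\|_{L^2(B)}\Big). \tag{6}$$

*Proof.* **Step 1: the kernels.** Take any sequences $c_j\to0$, $\tau_j\to\infty$ and $z_j\in Q_3$. Then $z_j\to p$. Write $\varepsilon_j=\varepsilon(z_j)$ and $\iota_j=\iota_{z_j}$, and pass to a subsequence along which $W_1$ converges in $C^\infty$.

Consider the operator $F\mapsto\int\phi\,U_\pm\,dw$, where $\phi\in C_c^\infty(\mathcal C_1)$ is fixed or $\phi=\chi\Gamma$. Express it in the chart $\iota_j$, with $z=\iota_jZ$ and $\hat z=\iota_j\hat Z$. Write
$$\hat Z-Z=R\,(S,\theta),\qquad R\ge0,\quad S\in\mathbb R,\quad\theta\in S^{n-2}.$$
We claim that, for $Z$ in a bounded set and $j$ large, its kernel is $R^{k-n}b_j(Z,R,S,\theta)$, where $b_j$ is smooth up to $R=0$ and has these properties:

1. On the support of $b_j$ we have $|S|\le C(1+R)$ and $RS\ge R^2/C-C$.
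2. Each derivative of $b_j$ is bounded by a polynomial in $R$, uniformly in $j$.
3. The $b_j$ converge in $C^\infty_{\rm loc}$, and the limit is the kernel of $\int\phi\,\mathcal R_\pm\,dw$, with $\Gamma$ replaced by $\Gamma_0$.

By (2), we may insert in (4) a fixed cutoff supported in $|t|<\delta$ and equal to one for $|t|\le\delta/2$. Write $\hat z-z=r(\sigma,\theta)$ with $r=|\hat y-y|$. For each sign of $t$, the map $(\lambda,\omega,|t|)\mapsto(\sigma,\theta,r)$ is smooth up to $t=0$. At $z=p$ and $t=0$ we have
$$\sigma=\pm\lambda/\sqrt{1-\lambda^2},\qquad\theta=\pm\omega,\qquad\partial r/\partial|t|=\sqrt{1-\lambda^2}.$$
For small $\delta$, the map is therefore a diffeomorphism on the region concerned, depending smoothly on $z$.

For every $z$, the set $\sigma=r=0$ corresponds to $\lambda=t=0$. Hence $\lambda$ and $\hat\lambda$ both have the form $\sigma\ell_1+r\ell_2$, and $|t|=r\ell_3$. Here the $\ell_i$ are smooth in $(z,\sigma,\theta,r)$, and $\ell_3>0$. In the chart,
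$$\sigma=\varepsilon_jS,\qquad r=\varepsilon_jR,\qquad \varepsilon^2/\varepsilon_j^2=1+Z_0/\tau_j,\qquad\hat\varepsilon^2/\varepsilon_j^2=1+\hat Z_0/\tau_j.$$
Property 1 follows from (2) and the bound $|\sigma|\le C(|\lambda|+|t|)$.

These formulas also bound all derivatives of $\Lambda$, $\omega$, $T=t/\varepsilon_j$, $\hat\lambda/\hat\varepsilon$, $\hat v'$, and of the Jacobian $\partial(\Lambda,\omega,T)/\partial(S,\theta,R)$, by polynomials in $R$. The same holds for the matrix $J_\varepsilon(\mathrm{Id}+tW_1)J_{\hat\varepsilon}^{-1}$. Since $d\hat Z=R^{n-1}dR\,dS\,d\theta$, we obtain the form of the kernel and property 2.

All these functions converge locally smoothly. By Taylor's formula, their limits satisfy
$$\hat Z-Z=(\Lambda T+\tfrac12aT^2,\omega T),\qquad(\hat\lambda/\hat\varepsilon,\hat v')=(\Lambda+aT,\omega).$$
The matrix tends to $\mathrm{Id}+TN$. In Case B, $N$ is the upper right block of $\lim W_1(p,(0,\omega),0)$. This proves property 3.

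Split each kernel smoothly into a near part, supported in $R\le2$, and a far part, supported in $R\ge1$. The far part is smooth. The near part is $|\hat Z-Z|^{k-n}$ times a smooth function of $Z$ and the polar coordinates of $\hat Z-Z$. Such a kernel defines a classical pseudodifferential operator of order $-k$, with symbol seminorms controlled by derivatives of that function. So the near parts converge locally in operator norm from $H^{-k}$ to $L^2$.

The principal symbols of $\mathcal T$ converge to (5). Since the sequences were arbitrary, the first assertion of the proposition follows.

**Step 2: a nonzero limit.** Suppose (6) fails. Then there are $c_j\to0$, $\tau_j\to\infty$ and $F_j$ with $\|F_j\|_{\tau_j}=1$ for which the supremum in (6) tends to zero. Choose $z_j$ so that
$$V_j=x_j^{\tau_j}F_j\circ\iota_j\quad\text{satisfies}\quad\|V_j\|_{H^{-k}(B)}\ge\tfrac12.$$
The set $\iota_j(B)$ meets $Q_2$. Hence $\iota_j$ maps any fixed bounded set into $Q_3$ for large $j$.

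Let $\mu=1+\hat Z_0/\tau_j\ge\frac12$ and $\hat z=\iota_j\hat Z$. Then $\hat x=\mu x_j$ and $\iota_j(\hat Z+Z)=\iota_{\hat z}(Z_0/\mu,Z'/\sqrt\mu)$. Consequently
$$\|V_j\|_{H^{-k}(\hat Z+B/2)}\le C\,(1+\hat Z_0/\tau_j)^{k+n-\tau_j}. \tag{7}$$
The same comparison shows that $x_j^{\tau_j}(U_+-U_-)\circ\iota_j$ and $x_j^{\tau_j}\langle\Gamma U_+\rangle\circ\iota_j$ tend to zero in $L^2_{\rm loc}$. Along a subsequence, $V_j\rightharpoonup V$ in $H^{-k}_{\rm loc}$, and
$$\|V\|_{H^{-k}(\hat Z+B/2)}\le Ce^{-\hat Z_0}\qquad\text{for all }\hat Z. \tag{8}$$

For bounded $Z$, property 1 gives $\hat Z_0\ge|\hat Z|/C-C$ on the support of the kernels. There, for any fixed $l$, the right side of (7) is $O((1+|\hat Z|)^{-l})$, uniformly for large $j$. Use a partition of unity at unit scale, properties 2 and 3, and dominated convergence. It follows that the far parts applied to $V_j$ converge, locally uniformly, to the limiting far parts applied to $V$.

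The near parts applied to $V_j$ converge weakly. Therefore
$$\int\phi\,(\mathcal R_+-\mathcal R_-)V\,dw=0\quad\text{for all }\phi\in C_c^\infty(\mathcal C_1),\qquad\langle\Gamma_0\mathcal R_+V\rangle=0. \tag{9}$$

Let $\mathcal T^0$ be the limit of the near parts of $\mathcal T$. The data and the far parts converge strongly, and the near parts converge in operator norm. So $\mathcal T^0(V_j-V)\to0$ in $L^2_{\rm loc}$. By Rellich's theorem, $V_j\to V$ in $H^{-k-1}_{\rm loc}$. The elliptic estimate for $\mathcal T^0$ now gives $V_j\to V$ in $H^{-k}_{\rm loc}$. Hence $V\ne0$.

**Step 3: the limit is zero.** By (8), $e^{Z_0}V$ is tempered. Conjugated by $e^{Z_0}$, the operators in (9) are convolutions with rapidly decreasing kernels. Their multipliers are the smooth functions $\int\phi\,(s_+-s_-)\,dw$ and $\langle\Gamma_0s_+\rangle$. By Lemma 4, near each $\zeta\in\mathbb R^n$ finitely many of these form a matrix with a smooth left inverse. The Fourier transform of $e^{Z_0}V$ therefore vanishes, a contradiction. ∎

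For regularity at the boundary we use the fold argument of [PU]. A *glancing* vector is a unit vector tangent to $\partial M$.

**Lemma 6.** Let a smooth function on $\partial SM$, defined near a strictly convex glancing vector, take equal values at the two ends of each short trajectory. Then its flow-invariant extension to $SM$ is smooth near that vector.

*Proof.* Take flow-box coordinates $(t,\gamma)$ with $t=0$ on $\{X\rho=0\}$. Then $\rho=r(\gamma)-t_1^2$, where $t_1$ is $t$ times a positive smooth function. Since $d\rho\ne0$, we may take $\gamma=(r,\gamma')$. The boundary $\{r=t_1^2\}$ has coordinates $(t_1,\gamma')$, and the two ends of a trajectory are exchanged by $t_1\mapsto-t_1$. By Whitney's theorem on even functions, the given function is smooth in $(t_1^2,\gamma')=(r,\gamma')$. ∎

## 4. Proof of Theorem 1

Use Case A with $k=1$, $P=X+A$ and $\Gamma=\Gamma_0$. Fix $c$ and $\tau$ as in Proposition 5, with $\tau$ large also in terms of $n$ and $m$. All local norms below are taken on compact subsets of $\{x>0\}$. Call a norm *controlled* if it is at most $C\|If\|_{H^s(\mathcal M)}$.

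**The data.** Let $u_\pm$ be given by (4). Let $\gamma_{z,w}\in\mathcal M$ be the vector at which the trajectory of $(z,v_z(w))$ is tangent to a level set of $x$. Then $u_+-u_-$ is a smooth matrix times $If(\gamma_{z,w})$. Since $\rho$ is concave along trajectories,
$$u_+=\mathbf 1_{\{X\rho>0\}}(u_+-u_-)\qquad\text{outside }M. \tag{10}$$
Where $\rho\le-c/2$, trajectories with small $|X\rho|$ miss $M$. There the indicator can be replaced by a smooth function.

For smooth compactly supported $b$, the operator
$$\mathcal L\mathsf g(z)=\int b(z,w)\,\mathsf g(\gamma_{z,w})\,dw\quad\text{maps }H^s(\mathcal M)\to H^{s+1/2},\qquad s\ge0. \tag{11}$$
Indeed, in flow-box coordinates $\mathcal L^*$ is a smoothly weighted ray transform. By the change of variables in Step 1, $\mathcal L\mathcal L^*$ is pseudodifferential of order $-1$. This proves (11) for $s=0$. Differentiation under the integral gives integer $s$, and interpolation gives the rest.

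**Fixing the gauge.** Define $q_0$ of degree $\le m-1$ by
$$\big\langle\Gamma_0\,(u_+-q_0)(z,v_z(\cdot))\big\rangle=0.$$
In the variables $(\lambda/\varepsilon,v')$, the matrix of this linear system tends to a Gram matrix as $\varepsilon\to0$, so it is invertible. The coefficients of $q_0$ come from $f$ by operators of order $-1$. They therefore lie in $H^1_{\rm loc}$ in the interior of $Q_3$.

Choose $\vartheta$, smooth up to $x=0$, equal to one on $Q_{3/2}$ and supported in $Q_2$. Put
$$f_1=f-P(\vartheta q_0),$$
and let $F_1$ correspond to $f_1$ by (3). The solutions (4) for $f_1$ are $u_\pm-\vartheta q_0$. Up to the factor $\varepsilon^{-1}$, the two data terms for $F_1$ in (6) are thus
$$u_+-u_-\qquad\text{and}\qquad(1-\vartheta)\langle\Gamma_0u_+\rangle.$$

The $L^2$ norm of $u_+$ on the band is at most $C\|f\|_{L^2}$. Rescaling and changing polynomial bases cost only powers of $x$ depending on $n$ and $m$. So $\|F_1\|_\tau<\infty$ by our choice of $\tau$. For the same reason, and by (10), the right side of (6) is at most $C\|If\|_{L^2}$. Hence $F_1$ is controlled in $H^{-1}_{\rm loc}$.

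On the support of $1-\vartheta$ we have $\rho\le-c/2$. By (10) and (11), $\mathcal TF_1$ is controlled in $H^{s+1/2}_{\rm loc}$. By (2), its values on a compact set depend only on the values of $F_1$ on a compact set. Elliptic regularity now gives:
$$f_1\text{ is controlled in }H^{s-1/2}_{\rm loc}. \tag{12}$$
If $m=0$, the proof is complete.

**The boundary condition.** On the exterior $\{\rho<0\}$, the function $q_1=\vartheta q_0$ is controlled in $L^2_{\rm loc}$ by (10), and satisfies $Pq_1=-f_1$. We claim that it is controlled there in $H^{s+1/2}_{\rm loc}$, up to $\partial M$.

This is Korn's inequality. Write $q_1$ as a pair of symmetric tensors of ranks $m-1$ and $m-2$. Up to terms of order zero, $P$ is the Euclidean symmetrized derivative on each tensor. For a tensor of rank $l$, every derivative of order $l+1$ is a linear combination of derivatives of order $l$ of its symmetrized derivative [Sh, Ch. 2]. So the derivatives of order $m$ of $q_1$ are combinations of derivatives of order $\le m-1$ of $f_1$ and $q_1$.

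On a smooth bounded domain, for every real $\sigma$, a distribution lies in $H^{\sigma+m}$ exactly when its derivatives of order $\le m$ lie in $H^\sigma$, with equivalent norms [T, §3.3]. Applying this with cutoffs, control of $q_1$ in $H^\sigma_{\rm loc}$ implies control in $H^{\min(\sigma+1,\,s+1/2)}_{\rm loc}$. Iteration proves the claim.

Extend $q_1|_{\rho<0}$ across $\partial M$ by Seeley's extension operator, using a locally finite partition of unity on $\{x>0\}$. The extension $q_2$ is independent of $s$, lies in $H^1_{\rm loc}$, and is controlled in $H^{s+1/2}_{\rm loc}$. Then $q=q_1-q_2$ lies in $H^1_{\rm loc}$ and vanishes outside $M$, so its trace on $\partial M$ is zero. By (12), $f-Pq=f_1+Pq_2$ is controlled in $H^{s-1/2}_{\rm loc}$. This is the required estimate.

Finally, suppose $f$ is smooth and $If=0$. Then $u_+=0$ outside $M$, so $q_2=0$ and $q=q_0$ on $O$. Near a glancing vector, choose a smooth invertible matrix $\mathsf W$ with $P\mathsf W=0$, and a smooth solution $b$ of $Xb=\mathsf W^{-1}f$. Since $If=0$, Lemma 6 applies to $b|_{\partial SM}$ and gives a smooth invariant extension $b^\sharp$. So $u_+=\mathsf W(b-b^\sharp)$ is smooth there. At other points over $M$ it is smooth because the exit is transversal. Hence $q$ is smooth. ∎

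## 5. Proof of Theorem 2

Using boundary normal coordinates, identify $M$ and $\tilde M$ near $p$, so that $g=\tilde g$ at boundary points. Let $\pi$ denote the base point projections.

### Conjugacies and averages

Let $Y,\tilde Y$ be positive multiples of $X,\tilde X$, with the same factor over $\partial M$. Suppose they have the same scattering relation and travel times near $S_p\partial M$. Take flow-box coordinates $(t,\gamma)$ and $(\tilde t,\tilde\gamma)$ for them.

On $\partial SM$, the functions $\tilde\gamma$ and $\tilde t-t$ take equal values at the two ends of each trajectory. By Lemma 6, their invariant extensions are smooth. They define a smooth map $\Psi:SM\to S\tilde M$ near $S_p\partial M$ which takes $Y$ to $\tilde Y$ and is the identity over $\partial M$.

In coordinates, $\pi\Psi-z$ and its $Y$-derivative vanish on $\partial SM$. Since $Y$ is transversal to $\partial SM$ on a dense subset,
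$$\pi\Psi(z,v)=z+O(\rho^2). \tag{13}$$
Extend $\Psi$ smoothly across the boundary.

For a smooth function $\Phi$ on $\mathcal U$, abbreviate $\langle\Phi(z,v_z(\cdot))\rangle$ to $\langle\Phi\rangle$. Regarded as a function of independent variables $(z,\varepsilon)$, it is smooth and even in $\varepsilon$, because $\chi$ is even. It thus extends to a smooth function of $(z,\varepsilon^2)$ near $(p,0)$. Substituting $\varepsilon^2=x/\tau$ gives functions on a fixed neighbourhood of $p$ that are bounded in $C^\infty$, uniformly for small $c$ and large $\tau$. This supplies the uniformity required in Proposition 5.

### Case (b)

Take $Y=X$ and $\tilde Y=\tilde X$, and set
$$\Phi=\pi\Psi,\qquad\psi=\langle\Phi\rangle,\qquad u=\Phi-\psi.$$
Over $M$ we have $X^2\Phi=\tilde G(\Phi,X\Phi)$. The fundamental theorem of calculus gives
$$\tilde G(\Phi,X\Phi)-\tilde G(\psi,X\psi)=-A_1Xu-A_0u,$$
with $A_0,A_1$ bounded in $C^\infty$. Therefore
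$$X^2u+A_1Xu+A_0u=f:=\tilde G(\psi,X\psi)-X^2\psi.$$
Since $\psi$ depends only on $z$, the function $f$ has degree $\le2$.

By (13), $u=O(\rho^2)$ over $O$. So the extensions of $u$ and $f$ by zero outside $M$ still satisfy the equation along trajectories. Thus $u_+=u_-=u$ on the band, and $\langle u\rangle=0$ by construction. Apply Proposition 5 in Case A, with $m=k=2$ and $\Gamma=\Gamma_0$. The function $F$ is bounded, so (6) gives $F=0$. Hence $u=0$ on the band.

On the band over $O$ we now have $|d\psi\,v|_{\tilde g}=|X\Phi|_{\tilde g}=1$. The band is open in each fibre, so $\psi^*\tilde g=g$. The identity $f=0$ says that $\psi$ takes trajectories to trajectories, so $\psi^*\tilde E=E$. By (13), $\psi$ fixes $\partial M$ and $d\psi(p)=\mathrm{Id}$. This proves case (b).

### Case (a)

**Equality of actions.** As in [DPSU], we first recover the action from the scattering relation. Let $\theta_g=\langle v,d\pi(\cdot)\rangle$ be the canonical 1-form. Extend the common scattering relation to the involution $\mathcal S$ of $\partial SM$ that exchanges the ends of trajectories. It is smooth, by the proof of Lemma 6.

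The closed form $d\theta_g-\pi^*\Omega$ annihilates $X$, so its pullback to $\partial SM$ is $\mathcal S$-invariant. The same holds for the second system, and $\theta_g=\theta_{\tilde g}$ on $\partial SM$. Hence the pullback of $\pi^*(\tilde\Omega-\Omega)$ is $\mathcal S$-invariant.

At a glancing vector $v$, the map $d\mathcal S$ sends $X$ to $-X$ and fixes the tangent space of $S\partial M$. Thus $(\tilde\Omega-\Omega)(v,\cdot)=0$ on $T\partial M$. So $\Omega$ and $\tilde\Omega$ have the same pullback to $\partial M$ near $p$. We can therefore choose local primitives $\alpha,\tilde\alpha$ that agree at boundary points and vanish at $p$.

The form $\Theta=\theta_g-\pi^*\alpha$ and the field $Y=X/(1-\alpha(v))$ satisfy $\Theta(Y)=1$ and $d\Theta(Y,\cdot)=0$. So the travel time of $Y$ has differential $\mathcal S^*\Theta-\Theta$, and it vanishes at glancing vectors. The same holds for $\tilde Y=\tilde X/(1-\tilde\alpha(v))$. The two travel times are therefore equal, and we obtain a conjugacy $\Psi$ from $Y$ to $\tilde Y$.

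**Fixing the gauge.** Let $\Phi_s=\pi\circ\exp(s\tilde Y)\circ\Psi$, and let $\Phi_s'$ be its $y$-component. The average $\langle\omega\cdot\Phi_s'\rangle$ is smooth in $(s,z,\varepsilon^2)$. Its $s$-derivative at $(0,p,0)$ is one. By (13), it is $O(\rho^2)$ when $s=0$ and $\varepsilon^2\ge0$.

The implicit function theorem gives a function $s(z)$, bounded in $C^\infty$ and $O(\rho^2)$ on $O$, for which this average vanishes. Put
$$\Phi=\Phi_{s(z)},\qquad\psi=\langle\Phi\rangle,\qquad\beta_0=ds-\alpha,\qquad\beta=\beta_0+\psi^*\tilde\alpha.$$
Over $O$, both $\Phi-z$ and $\psi-z$ are $O(\rho^2)$. In particular, $d\psi(p)=\mathrm{Id}$ and $\beta_0(p)=\beta(p)=0$. Also,
$$\langle\Phi-\psi\rangle=0,\qquad\langle\omega\cdot(\Phi-\psi)'\rangle=0. \tag{14}$$

**The equation.** Along an orbit of $X$ over $M$, the point $\Phi$ traces a trajectory of the second system. Its $\tilde Y$-time advances at the rate $1+\beta_0(v)$. Hence its speed $|X\Phi|_{\tilde g}$ equals
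$$\mu[\Phi]:=1+\beta_0(v)+\tilde\alpha_\Phi(X\Phi).$$
Let $\tilde C$ denote the Christoffel symbols of $\tilde g$. The equation of motion is $\mathcal N[\Phi]=0$, where
$$\mathcal N[\Phi]:=\mu\big(X^2\Phi+\tilde C_\Phi(X\Phi,X\Phi)-\mu\tilde E_\Phi X\Phi\big)-(X\mu)X\Phi,\qquad\mu=\mu[\Phi].$$
Substitute $\psi$ for $\Phi$ in these two expressions. Then $\mu[\psi]=1+\beta(v)$, and
$$d\psi^{-1}\mathcal N[\psi]=(1+\beta(v))\,b-b_0v,$$
where the vector $b$ and the scalar $b_0$ have degree $\le2$.

Let $u_1=d\psi^{-1}(\Phi-\psi)$. The expression $\mathcal N[\Phi]$ is affine in $X^2\Phi$. Subtracting $\mathcal N[\psi]$ from it gives
$$(1+\beta(v))X^2u_1-(\psi^*\tilde\alpha)(X^2u_1)\,v+B_1Xu_1+B_0u_1=-(1+\beta(v))\,b+b_0v,$$
with $B_0,B_1$ bounded in $C^\infty$.

Apply the linear map $\xi\mapsto(\xi+\beta(\xi)v)/(1+\beta(v))$, which fixes $v$. The leading term becomes $X^2u_1+\beta_0(X^2u_1)v$. Hence $u=u_1+\beta_0(u_1)v$, written in the orthonormal frame, satisfies
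$$X^2u+A_1Xu+A_0u=f:=-b+(b_0-\beta(b))\,v.$$
All these substitutions are uniformly invertible on a small fixed $\mathcal U$, so $A_0,A_1$ are bounded in $C^\infty$. Since $J_\varepsilon v=(\lambda/\varepsilon,v')$, the source $f$ has the form (3) in Case B, with $F=O(\varepsilon^{-1})$. As before, we extend $u$ and $f$ by zero and get $u_+=u_-=u$ on the band.

It remains to express (14) in terms of $U=\varepsilon^{-2}J_\varepsilon u$. We have
$$U_1:=\varepsilon^{-2}J_\varepsilon u_1=U-\frac{\beta_0(J_\varepsilon^{-1}U)}{1+\beta_0(v)}\,(\Lambda,v').$$
So (14) says that $\langle\Gamma U\rangle=0$, where
$$\Gamma U=\big(U_1,\ \omega\cdot(d\psi\,J_\varepsilon^{-1}U_1)'\big).$$
This matrix is bounded in $C^\infty$ as a function of $(z,\varepsilon,w)$, and equals $\Gamma_0$ at $z=p$, $\varepsilon=0$. Proposition 5 gives $F=0$, so $\Phi=\psi$ on the band over $O$.

There we have $|d\psi\,v|_{\tilde g}=1+\beta(v)$. The band is open in each fibre and invariant under $v\mapsto-v$. It follows that $\beta=0$ and $\psi^*\tilde g=g$. Finally, $\beta=0$ means $\psi^*\tilde\alpha=\alpha-ds$, so $\psi^*\tilde\Omega=\Omega$. ∎

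## 6. Proof of Theorem 3

Write $M_t=\{h>t\}$ and $\Sigma_t=\{h=t\}$, for $t\ge h_0$. By convexity, a trajectory starting in $M_t$ with $Xh\ge0$ stays in $M_t$ until it leaves $M$. If $Xh\le0$, the same holds backwards in time.

### Part (1)

Let $u$ solve $(X+A)u=f$ with $u=0$ over $\partial M$. It exists because $If=0$, and it is smooth over the interior.

Every vector based close to a boundary point reaches $\partial M$ in a short time, forwards or backwards. So near $\partial M$, the function $u$ equals the smooth function $q$ of Theorem 1.

Let $t$ be the least level $\ge h_0$ such that $u$ has degree $\le m-1$ over $M_t$. Suppose $t>h_0$, and let $p\in\Sigma_t$ be an interior point of $M$. Let $\hat q$ be the fibrewise orthogonal projection of $u$ onto functions of degree $\le m-1$. Near $p$, the function $u-\hat q$ vanishes over $\{h\ge t\}$, and $(X+A)(u-\hat q)$ has degree $\le m$. The preceding paragraph, applied to the domain $\{h\le t\}$, shows that $u-\hat q$ has degree $\le m-1$ near $p$.

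Thus $u$ has degree $\le m-1$ near all of $\Sigma_t$. By compactness, this contradicts the choice of $t$. So $t=h_0$, and density of $M_{h_0}$ completes the proof.

### Part (2)

Call a smooth map from an open subset of $M$ to $\tilde M$ a *matching* if it preserves the metric and the force and is the identity on $\partial M$. Its differential at boundary points is the identity. On a connected domain, a matching is determined by its 1-jet at one point. We use the standard fact that $C^1$ local isometries are smooth. Embed $\tilde M$ in a closed manifold and extend its system.

Every point of $M_t$ is joined to $\partial M$ by a trajectory in $M_t$. So $M_t$ carries at most one matching, and there is a least $t\ge h_0$ for which it carries one. Call this matching $\psi$, and suppose $t>h_0$. We extend $\psi$ near each $p\in\Sigma_t$.

**Boundary points.** If $p\in\partial M$, Theorem 2 gives a matching near $p$. Since $n\ge3$, every nearby $z\in M_t$ has a unit vector with $X\rho=Xh=0$. Its trajectory stays in $M_t$ and reaches $\partial M$ in a short time. So the two matchings agree at $z$.

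**Interior points.** Let $p$ be interior. On a half-ball of $M_t$ at $p$, the maps $\psi$ and $d\psi$ are uniformly continuous, and the equation $\nabla d\psi=0$ bounds all higher derivatives. Hence $\psi$ extends to a diffeomorphism $\hat\psi$ near $p$. A trajectory tangent to $\Sigma_t$ at $p$ is mapped to a trajectory in $\tilde M$ passing through $\hat\psi(p)$. By strict convexity, $\hat\psi(p)\notin\partial\tilde M$.

Pull the second system back by $\hat\psi$. It agrees with the first on $\{h\ge t\}$, so $\{h\le t\}$ is strictly convex at $p$ for both. We check that their local data agree.

Let $(z,v)$ enter $\{h\le t\}$ near $S_p\Sigma_t$, and let $(z_1,v_1)$ be its exit vector for the first system. The rest of this trajectory consists of two arcs in $M_t$. Since the scattering relations on $\partial M$ agree, $\psi$ maps these arcs to initial and final arcs of a single trajectory in $\tilde M$.

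Let $T$ be the duration of that trajectory minus the durations of the two arcs. It is continuous in $(z,v)$, and vanishes when $v$ is tangent to $\Sigma_t$. So the pulled-back flow takes $(z,v)$ to $(z_1,v_1)$ in the small time $T$. As $h$ is strictly convex along this short arc, $T$ is its exit time from $\{h\le t\}$. Thus the local scattering relations agree. In case (b), the local travel times agree too.

Theorem 2 now gives an isometry on $\{h\le t\}$ near $p$, which preserves the force and equals the identity to first order on $\Sigma_t$. Its composition with $\hat\psi$ joins $\psi$ to form a $C^1$, hence smooth, matching near $p$.

**Gluing.** By compactness, there is $r>0$ such that an extension exists on the ball $B(p,3r)$ for every $p\in\Sigma_t$. If $B(p,r)$ meets $B(p',r)$, both extensions are defined on $B(p',r)$ and have the same 1-jet at $p'$. They therefore agree there. We obtain a matching on $M_{t'}$ for some $t'<t$, a contradiction. Hence $\psi$ is defined on $M_{h_0}$.

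**The residual set.** For interior $z$, define $\Psi(z,v)$ by following $(z,v)$ to its exit and then running the second flow backwards for the same time. This map is smooth. If $z\in M_{h_0}$ and $dh(v)\ge0$, then $\Psi(z,v)=d\psi_zv$.

By density and compactness, at every interior point $z$ the map $\Psi(z,\cdot)$ agrees on some closed hemisphere with a linear isometry $L_z$. Any two closed hemispheres meet, and the 1-jet of $\Psi(z,\cdot)$ at a common point determines both linear maps. So $L_z$ is unique. By compactness it is continuous in $z$, and its base point extends $\psi$ continuously.

Let $e$ be a local unit vector field, and put $\psi_\pm(z)=\pi\Psi(z,\pm e(z))$. Consider the open sets
$$M_{h_0}\cap\operatorname{int}\{dh(e)\ge0\}\qquad\text{and}\qquad M_{h_0}\cap\{dh(e)<0\}.$$
Their closures cover the domain of $e$. On these closures, $(\psi,L)$ equals $(\psi_+,d\psi_+)$ and $(\psi_-,d\psi_-)$ respectively. Hence $\psi$ is $C^1$ with $d\psi=L$, and so it is smooth in the interior. Near $\partial M$ it agrees with the matchings of Theorem 2, by the boundary argument above and density. It preserves the force by continuity.

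Thus $\psi:M\to\tilde M$ is a matching. It is open on the interior, so it maps interior points to interior points. It is therefore a local diffeomorphism of compact connected manifolds with boundary, hence a covering. Each boundary point has exactly one preimage, so $\psi$ is a diffeomorphism. ∎
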